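\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\title[The Hodge standard conjecture for Tate classes]{The Hodge standard conjecture for Tate classes on abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\bF{\mathbf F}
\newcommand\bP{\mathbf P}
\newcommand\bQ{\mathbf Q}
\newcommand\bT{\mathbf T}
\newcommand\bZ{\mathbf Z}
\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cZ{\mathcal Z}

\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\num}{num}
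\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{abstract}
We show that the $\ell$-adic Tate classes on an abelian variety over a finitely generated field of characteristic $p$ have a canonical rational structure, common to all $\ell\neq p$, which satisfies the Hodge standard conjecture. The main step is that the inverse of the Lefschetz operator of any smooth projective variety takes rational values on pairs of algebraic cycles.
\end{abstract}

\maketitle

\section{Introduction}
Using Ancona's theorem on rank 2 motives \cite{Anc}, Koshikawa \cite{Kos} proved the numerical Hodge standard conjecture for $A\times A$ and $A\times E$, where $A$ is a simple abelian variety of prime dimension and $E$ is an elliptic curve. Agugliaro \cite{Agu} then treated all powers of such an $A$. This year, the Hodge conjecture for CM abelian varieties was proved in the preprint \cite{OAI}. By earlier work of Milne, this settles the case of finite fields, as follows.

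Fix a prime $p$ and an algebraic closure $\bF$ of $\bF_p$. The letter $\ell$ always denotes a prime different from $p$. For an abelian variety $A$ over a finitely generated field $K$ of characteristic $p$, let
\[
\cT^n_\ell(A)\subset H^{2n}(A_{\overline K},\bQ_\ell(n))
\]
be the space of \emph{Tate classes}, i.e., classes fixed by an open subgroup of the Galois group. For an abelian variety over $\bF$, we use any model over a finite field.

\begin{thm}[\cite{OAI} with \cite{Mil99, Mil02}; see {\cite[3.1, 3.6]{Mil26}}]\label{finite}
Let $A_0$ be an abelian variety over $\bF$. The cycle class map induces an isomorphism $\cZ^n_{\num}(A_0)_{\bQ}\otimes\bQ_\ell\cong\cT^n_\ell(A_0)$ for every $\ell$, and the Hodge standard conjecture holds for $A_0$.
\end{thm}

By specialization, the Hodge standard conjecture follows for \emph{algebraic} classes on abelian varieties over any field. Over an infinite field $K$, however, the Tate conjecture is open; see \cite{BJ} for fourfolds. For a Tate class which is not known to be algebraic, the self-intersection is a priori an $\ell$-adic number, and has no sign. In this paper, we extend the Hodge standard conjecture to all Tate classes.

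\begin{thm}\label{main:abelian}
Let $A$ be an abelian variety of dimension $g$ over a finitely generated field $K$ of characteristic $p$. There is a canonical graded $\bQ$-subalgebra $\cR^*(A)\subset\prod_{\ell}\cT^*_\ell(A)$ with the following properties.
\begin{enumerate}
\item It contains the classes of all algebraic cycles on $A_{\overline K}$.
\item The map $\cR^n(A)\otimes\bQ_\ell\to\cT^n_\ell(A)$ is an isomorphism for all $n$ and $\ell$.
\item For every polarization $L$ and every $n\leq g/2$, the pairing
\[
(\alpha,\beta)\mapsto(-1)^n\alpha\cdot\beta\cdot L^{g-2n}
\]
on $\cR^n(A)$ is $\bQ$-valued and independent of $\ell$, and it is positive definite on the kernel of $L^{g-2n+1}$.
\end{enumerate}
\end{thm}

The algebra $\cR^*(A)$ consists of the families of Tate classes which specialize to the class of a single algebraic cycle with $\bQ$-coefficients at one closed point of a model, or equivalently at every closed point. The name \emph{rational Tate classes} was introduced by Milne \cite{Mil09} for such a structure over $\bF$. The sign in (3) is inherited from Theorem \ref{finite}. The work lies in (2).

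\begin{rem}
We do not prove that the elements of $\cR^*(A)$ are algebraic, which would be the Tate conjecture, and we do not treat crystalline cohomology. In characteristic zero, the analogue of (2) with Hodge classes in place of $\cR^*(A)$ amounts to the Mumford--Tate conjecture, about which we say nothing.
\end{rem}

We deduce Theorem \ref{main:abelian} from a statement about arbitrary varieties, whose proof does not use Theorem \ref{finite}. Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic $p$, with an ample class $L$. For algebraic cycles $y,y'$ of dimension $n\leq d/2$, the hard Lefschetz theorem \cite{Del} allows us to define
\[
\lambda_L(y,y')\coloneqq\Bigl(\int_X (L^{d-2n})^{-1}(y)\cdot y'\Bigr)_\ell\in\prod_\ell\bQ_\ell .
\]

\begin{thm}\label{main:general}
The element $\lambda_L(y,y')$ is a rational number, the same for all $\ell$.
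\end{thm}

\begin{rem}
This is predicted by the Lefschetz standard conjecture. In characteristic zero it is clear from Betti cohomology. In characteristic $p$, the numbers $\lambda_L(y,y')$ generate the field of coefficients of Andr\'e's motivated cycles \cite{And1}, so the theorem says that this field is $\bQ$. The use of the inverse Lefschetz operator on an abelian pencil to move classes between fibers, in Section \ref{sec:tate}, follows Andr\'e \cite{And1, And2}.
\end{rem}

Let us outline the proof for $\lambda=\lambda_L(y,y)$. We first show that $t-\lambda$ is a rational number times a square for many integers $t$. The idea of comparing discriminants at different primes is taken from \cite{Anc, AM}. Next, we realize large sparse matrices involving $\lambda$ as intersection matrices of degenerations, and bound the torsion of their cokernels almost linearly in their size. As in Gabber's theorem \cite{Gab}, the torsion is controlled by Frobenius eigenvalues. If $\lambda_\ell$ satisfied no small polynomial equation modulo a large prime $\ell$, then fast matrix multiplication would produce a sparse matrix violating this bound. Finally, a sieve combines these equations with the square classes to show that $\lambda$ is rational.

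\section{A lemma on vanishing cycles}
Varieties are over $\bF$ unless stated otherwise, and $F$ is the geometric Frobenius of a finite field of definition. Cohomology of degree $2i$ is twisted by $(i)$. A class is \emph{integral} if it comes from $\bZ_\ell$-cohomology. We use the weak Lefschetz theorem in its integral form \cite[4.1.6]{Del}: the restriction to a smooth ample divisor $H$ is bijective in degrees less than $\dim H$, and injective with torsion-free cokernel in degree $\dim H$.

Let $X$ be smooth and projective of dimension $2n+1\geq3$. Call $L$ \emph{good} if $L=L'+2L''$, where $L'$ is very ample and $L''$ is the pullback of a very ample class by a birational morphism. Then $|L|$ contains a Lefschetz pencil. Indeed, for a general point $x$, the sections singular at $x$ have arbitrary quadratic part at $x$ and separate tangent vectors elsewhere, so a general singular member has just one ordinary double point.

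For a smooth $H\in|L|$, let $V_\ell(H)$ be the orthogonal complement of $H^{2n}(X,\bQ_\ell)$ in $H^{2n}(H,\bQ_\ell)$, equipped with $(-1)^n$ times the cup product. This form is nondegenerate, and its isometry class does not depend on $H$.

\begin{lem}\label{disc}
Let $L$ be good, and let $(X,L)$ be defined over $\bF_q$. There is a smooth $H\in|L|$ over a finite extension of $\bF_q$ such that $\det(1-F\mid V_\ell(H))$ is nonzero and equals the discriminant of $V_\ell(H)$ modulo squares for every $\ell$. This determinant is a rational number independent of $\ell$.
\end{lem}

\begin{proof}
The last statement follows from the Weil conjectures. Enlarging $\bF_q$, take a Lefschetz pencil over $\bF_q$. By the Picard--Lefschetz formula \cite[XV 3.4]{SGA7}, which includes $p=2$, the geometric monodromy group on $V_\ell$ is topologically generated by reflections in vectors of square $2$. It has no invariants \cite[6.2.12]{Del}, so these vectors span $V_\ell$. The product of the reflections in a basis has no fixed vector. By the Chebotarev theorem for one $\ell$, there is a closed point of even degree whose fiber $H$ has $\det(1-F)\neq0$.

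Now let $\ell$ be arbitrary. Normalize the spinor norm so that the reflection in $\delta$ has norm $\delta^2/2$. It is trivial on the geometric monodromy, hence on Frobenius elements of even degree. An isometry $F$ without fixed vectors has spinor norm $\operatorname{disc}(V_\ell)/\det(1-F)$ by \cite{Zas}.
\end{proof}

\begin{lem}\label{reduction}
It suffices to prove Theorem \ref{main:general} in the following case: $X$ is a variety of dimension $2n+1\geq3$ over $\bF$, $L$ is very ample, $y=y'$ is a smooth connected subvariety $Z$, and $L^{-1}[Z]$ is integral for every $\ell$.
\end{lem}

\begin{proof}
By specialization and bilinearity, we may work over $\bF$ with $y=y'$ an integral cycle and $L$ good. The cases $n=0$ and $2n=d$ are clear. Otherwise, by Kleiman's construction \cite[\S5]{Kle}, there is a smooth subvariety $Z$ of class $\pm(d-n-1)!\,y+jL^{d-n}$ for some $j\in\bZ$. It is the degeneracy locus of general sections of a sufficiently positive vector bundle. It is therefore isomorphic to the zero locus of a section of a very ample bundle on some $X\times\bP^k$, and is connected by Sommese's argument \cite[7.1.1]{Laz}, which uses only affine vanishing.

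A general complete intersection of dimension $2n+1$ and large degree through $Z$ is smooth. By weak Lefschetz, passing to it multiplies $\lambda_L(Z,Z)$ by a nonzero rational number. So we may assume $d=2n+1$.

Take $H$ as in Lemma \ref{disc}, over a field of definition of $y$, and let $\Pi\in\bZ[1/p][T]$ be the characteristic polynomial of $F$ on $V_\ell(H)$. By weak Lefschetz and duality, $y$ is the pushforward of an integral class $\eta$ on $H$. The class $\Pi(F)\eta$ comes from $X$ rationally, hence integrally. Thus $\Pi(1)L^{-1}y$ is integral for all $\ell$. Now apply Kleiman's construction to a suitable multiple of $y$.
\end{proof}

Until the end of Section \ref{sec:rational}, we fix $(X,L,Z)$ as in Lemma \ref{reduction}, and put
\[
\lambda\coloneqq\lambda_L(Z,Z)\in\prod_\ell\bZ_\ell .
\]
Implied constants may depend on these data. Set
\[
\phi(m)\coloneqq\int_Z\frac{c(N_{Z/X})}{1+mL},\qquad
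\Theta_m\coloneqq\{m(\phi(m)-(-1)^ni) : i\in\bZ,\ 0\leq i\leq m/3\}.
\]
Note that $\phi$ is a polynomial with leading term $(-m)^n\deg Z$.

\begin{prop}\label{square}
If $m$ is large and $t\in\Theta_m$, there is a squarefree integer $c_t$ such that $c_t(t-\lambda_\ell)$ is a nonzero square in $\bQ_\ell$ for every $\ell$.
\end{prop}

\begin{proof}
Let $X'$ be the blowup of $X$ at $2i$ points of $Z$, with exceptional divisor $E$. Let $Z'$ be the strict transform of $Z$, and put $L'=mL-2E$. Let $\widetilde X$ be the blowup of $X'$ along $Z'$, with exceptional divisor $\widetilde E$. The class $(2i+1)L-E$ is very ample, and $I_{Z'}(m_0L-E)$ is globally generated for a fixed $m_0$. Hence $L'$ and $L'-\widetilde E$ are good for large $m$. Since $\dim Z'$ is less than its codimension, a general $H\in|L'|$ containing $Z'$ is smooth. Its strict transform $\widetilde H$ is the blowup of $H$ along $Z'$.

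Let $u=[Z']-(L'^{-1}[Z'])|_H$ be the projection of $[Z']$ to $V_\ell(H)$. By the blowup formula, the image of $H^{2n}(\widetilde X)$ in $H^{2n}(\widetilde H)$ is the sum of $H^{2n}(X')$, $\bQ_\ell[Z']$ and the orthogonal complement of $H^{2n}(H)$. This sum is direct by weak Lefschetz. Therefore $u\neq0$, and $V_\ell(\widetilde H)$ is the orthogonal complement of $u$ in $V_\ell(H)$. Lemma \ref{disc}, applied to $X'$ and $\widetilde X$, shows that $u^2$ is nonzero, and that its square class is represented by a rational number independent of $\ell$.

It remains to compute $u^2=(Z'\cdot Z')_H-\lambda_{L'}(Z',Z')$. The normal bundle of $Z'$ in $X'$ is $N_{Z/X}(-E)$, and the coefficient of $x^n$ in $(1-x)^{n+1}/(1-2x)$ is $(1+(-1)^n)/2$. So $(Z'\cdot Z')_H=\phi(m)-(1+(-1)^n)i$. From $[Z']=[Z]\pm E^{n+1}$ and $E^{2n+1}=2i$, we get $\lambda_{L'}(Z',Z')=\lambda/m-i$. Thus $u^2=(t-\lambda)/m$.
\end{proof}

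\section{A bound for component groups}
Let $Y$ be a smooth projective variety of dimension $2e$ over $\bF_q$, and let $f\colon Y\to\bP^1$ be a surjective morphism which is smooth over $1$. Let $b$ be a bound for the sums of the Betti numbers of $Y$ and of $f^{-1}(1)$. Let $\bT_\ell$ be $H^{2e-1}(Y_{\overline\eta},\bZ_\ell(e))$ modulo torsion, where $\overline\eta$ is a geometric generic point, and let $I$ be the inertia group at $0$.

\begin{prop}\label{component}
For each $\ell$, let $\Phi_\ell$ be an $F$-stable subquotient of $H^1(I,\bT_\ell)_{\tors}$ on which $F$ acts trivially. Then $\sum_\ell\log|\Phi_\ell|=O(eb\log(qb))$, with an absolute implied constant.
\end{prop}

\begin{proof}
We repeat the fiber over $0$ many times by a base change, and compare the resulting Tamagawa factors with a special value of the $L$-function. The order of vanishing is bounded on average by the explicit formula, as in \cite{Bru}.

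Change coordinates so that $I$ is the inertia group at $\infty$, and $f$ is smooth over an open subset $U\subset\mathbf A^1$ containing $0$. Let $T\geq4$ be an integer, to be chosen of size $O(b)$. After multiplying $q$ by a factor at most $\max(q,T^4)$, we may assume $q\geq T^2$. Choose a prime $D$ with $2T+2\leq D\leq5T$, and a polynomial $P$ of degree $T$ with $T$ distinct roots in $\bF_q^\times$. Consider the maps
\[
\psi(x)=x^2\bigl(1/P(x)+Q(x)\bigr),\qquad Q\in\bF_q[x]\text{ monic of degree }D-T-2 .
\]
Each $\psi$ is separable of prime degree $D$, and is ramified over $0\in U$. Hence $U'=\psi^{-1}(U)\to U$ is surjective on geometric fundamental groups.

The sheaf $\bT_\ell\otimes\bQ_\ell$ on $U$ is pure of weight $-1$ and geometrically semisimple \cite{Del}. Let $W$ be the complement of its geometrically constant part. Write $\cF$ and $\cF_\psi$ for the direct images of $W$ and $\psi^*W$ on $\bP^1$. These sheaves have cohomology only in degree $1$, where it is pure of weight $0$, and their stalks have weights $\leq-1$. We have $\dim H^1(\cF)\leq b$ by the decomposition theorem. So the total conductor of $\cF$ is at most $3b$, and $H_\psi\coloneqq H^1(\bP^1_{\bF},\cF_\psi)$ has dimension at most $3bD$. The characteristic polynomial of $F$ on $H_\psi$ is the weight $0$ factor of $L(U',\psi^*\bT_\ell)$. It is therefore rational and independent of $\ell$. Its roots become algebraic integers after multiplication by $q^e$ \cite[XXI 5]{SGA7}.

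We claim that the average of $\Tr(F^j\mid H_\psi)$ over $Q$ is $O(b)$ for $1\leq j\leq T$. Apply the trace formula. Each $x\in\bP^1(\bF_{q^j})$ contributes at most $bq^{-j/2}$. We may replace $\cF_\psi$ by $\psi^*\cF$, and omit $0$, $\infty$ and the roots of $P$, since this affects $O(T)$ points. We may also omit the at most $2q^{j/2}$ points lying in smaller extensions of $\bF_q$. For each remaining $x$, the value $\psi(x)$ is uniformly distributed in $\bF_{q^j}$. The sum of the traces of $\cF$ over $\bF_{q^j}$ has absolute value at most $2b$, and the claim follows.

Let $r$ be the multiplicity of $1$ among the eigenvalues $\alpha$ of $F$ on $H_\psi$. Then
\[
r\leq\sum_\alpha\Bigl|\frac1T\sum_{j=0}^{T-1}\alpha^j\Bigr|^2
=\frac{\dim H_\psi}{T}+\frac2T\sum_{j=1}^{T-1}\Bigl(1-\frac jT\Bigr)\Tr(F^j\mid H_\psi).
\]
So we can choose $\psi$ with $r\leq c_0b$, where $c_0$ is an absolute constant. We take $T=\lceil2(c_0+2)b\rceil$. Put $L^*=\prod_{\alpha\neq1}(1-\alpha)\in\bZ[1/p]$. Its prime-to-$p$ part is at most $(2q^e)^{3bD}$.

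Write $\Phi_\ell=\Phi'/\Phi''$ and consider the exact sequence
\[
H^1(U'_{\bF},\psi^*\bT_\ell)\to\bigoplus_{x\notin U'}H^1(I_x,\psi^*\bT_\ell)\to H^2_c(U'_{\bF},\psi^*\bT_\ell).
\]
The roots of $P$ give a subgroup $(\Phi')^T$ of the middle term. Let $\Lambda$ be its preimage, so that $\Lambda\otimes\bQ_\ell=H_\psi$. The last term is generated by $b$ elements, and hence so is the cokernel of $\Lambda\to\Phi_\ell^T$. Let $\Lambda_0\subset\Lambda$ be the preimage of the generalized $1$-eigenspace of $H_\psi$. The torsion of $\Lambda$ is generated by $b$ elements, so $\Lambda_0$ is generated by $r+b$ elements. Since $F$ acts trivially on $\Phi_\ell^T$, we obtain
\[
|L^*|_\ell^{-1}=|\coker(1-F\mid\Lambda/\Lambda_0)|\geq|\Phi_\ell|^{T-2b-r}\geq|\Phi_\ell|^{T/2}.
\]
The product over $\ell$ gives $\sum_\ell\log|\Phi_\ell|\leq30b\log(2q^e)$.
\end{proof}

\section{Degenerations with a given intersection matrix}
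Let $Z',Z''$ be general intersections of $n+1$ members of $|L|$, so that $Z,Z',Z''$ are smooth, connected and disjoint. For $Z^*\in\{Z,Z',Z''\}$ and an integer $c>0$, put
\[
a(Z^*)=\int_{Z^*}\frac{c(N_{Z^*/X})}{1+cL},\qquad
\kappa(Z^*)=\int_{Z^*}\frac{c(N_{Z^*/X})}{(1+cL)^2}.
\]
Their leading terms in $c$ are $(-c)^n\deg Z^*$ and $(n+1)(-c)^n\deg Z^*$. Choose $c_1>0$ such that all $I_{Z^*}(c_1L)$ are globally generated. Fix $c>3c_1$ so large that $(-1)^n\kappa(Z)>0$ and
\[
\sigma\coloneqq a(Z')-7\kappa(Z')-\lambda_{cL}(Z',Z')\neq0 .
\]
Note that $\lambda_{cL}(Z,Z)=\lambda/c$, while $\lambda_{cL}$ is a positive rational number on any pair involving $Z'$ or $Z''$.

Let $Q_\nu$ denote the cube graph on $\{0,1\}^\nu$. Consider the following data:
\begin{itemize}
\item a subgraph $\Gamma\subset Q_\nu$, with labels $Z_v\in\{Z,Z',Z''\}$ which differ on adjacent vertices;
\item an integer $m\geq1$, and integers $1\leq m_{vw}\leq m$ for the edges of $\Gamma$, with $m_{vw}=0$ for all other pairs;
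\item positive integers $d_v\geq2m\nu$ for $v\in\Gamma$, and an integer $R\geq60\max d_v$.
\end{itemize}
Define a symmetric matrix $G=(G_\ell)_\ell$, indexed by the vertices of $\Gamma$, by
\begin{align*}
G_{vw}&=\lambda_{cL}(Z_v,Z_w)\,m_{vw}\qquad(v\neq w),\\
G_{vv}&=\bigl(a(Z_v)-\lambda_{cL}(Z_v,Z_v)\bigr)d_v+\kappa(Z_v)(R-7d_v).
\end{align*}
The matrix $cG_\ell$ has entries in $\bZ_\ell$.

\begin{prop}\label{matrix}
We have $\sum_\ell\log|\coker(cG_\ell)_{\tors}|\leq2^\nu R^{O(1)}$.
\end{prop}

\begin{proof}
We construct a family to which Proposition \ref{component} applies, over a field $\bF_q$ with $\log q\leq R^{O(1)}$.

\emph{Step 1: a surface.} Choose polynomials $P_1(s),\dots,P_\nu(s)$ of degree $m$ with $m\nu$ distinct rational roots. Let $t,s$ be coordinates on $\bP^1\times\bP^1$. In the total space of $\cO(1,m)^{\oplus\nu}$, define $B'$ by
\[
y_i(y_i-P_i(s))+t\bigl(a_i(s)y_i+g_i(t,s)\bigr)=0\qquad(1\leq i\leq\nu),
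\]
where $a_i$ has degree $\leq m$ and $g_i$ has bidegree $\leq(1,2m)$. This is a finite flat cover of degree $2^\nu$. The fiber $t=0$ is the nodal union of the rational curves $C_v=\{y_i=v_iP_i(s)\}$, $v\in Q_\nu$. Adjacent curves meet in $m$ points, and the others are disjoint.

For general $a_i,g_i$, the surface $B'$ and its fiber $t=1$ are smooth. Indeed, along $t=0$ it suffices that $g_i(0,s)$ be prime to $P_i$. Elsewhere, the $1$-jet of the $i$-th equation in the variables $(t,s,y_i)$ is arbitrary, so the Jacobian matrix drops rank in codimension $3$, or in codimension $2$ if $t$ is fixed. These conditions involve $O(R)$ variables and parameters, and polynomials of degree $O(R)$. By B\'ezout's theorem, the bad parameters lie in a hypersurface of degree $R^{O(R)}$, which can be avoided over a field of the allowed size.

For every edge $vw$ of $Q_\nu$, blow up $m-m_{vw}$ points of $C_v\cap C_w$. Blow up further smooth points of the fiber so that $C_v^2=-d_v$ for $v\in\Gamma$. Put $K=\max d_v$. We can arrange that the set $\Sigma$ of all these points is rational and lies over at most $2K$ values of $s$. Let $B$ be the resulting surface, and $E$ the sum of the exceptional curves. On $B$ we have $C_v\cdot C_w=m_{vw}$ for $v\neq w$.

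\emph{Step 2: a line bundle.} Let $M_0$ be the pullback of $\cO(3K,3K)$, which is very ample on $B'$. Its sections include any product over distinct indices $i$ of factors $y_i$ or $y_i-P_i$, multiplied by any polynomial in $s$ of degree $\leq2K$. So the points of $\Sigma$ are linearly independent for $M_0$, and each subset of $\Sigma$ is cut out by quadrics. Thus $2M_0-E'$ is globally generated for each divisor $0\leq E'\leq E$, and $3M_0-E$ is very ample.

The same products, together with the multiples of $t$, show that $M_0-\Delta$ is globally generated on $B'$ for any union $\Delta$ of curves $C_v$. Such a $\Delta$ has multiplicity at most $2$ at each point. Hence $5M_0-2E$ and $5M_0-2E-\Delta$ are globally generated on $B$, where $\Delta$ now denotes the strict transform. Put
\[
M=18M_0-7E+\cO(0,R-54K-7m\nu).
\]
Then $M\cdot C_v=R-7d_v$ for $v\in\Gamma$. Let $W\subset X\times B$ be the union of the $Z_v\times C_v$, $v\in\Gamma$, which are pairwise disjoint. Its ideal is the product of three ideals of subvarieties $Z^*\times\Delta$. Therefore $I_W\otimes(cL\boxtimes M)$ is the tensor product of a globally generated sheaf and a very ample line bundle.

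\emph{Step 3: a hypersurface.} Let $Y\in|cL\boxtimes M|$ contain $W$. For a component $C$ of the fiber $B_0$, let $\widetilde X_C$ be the blowup of $X$ along $Z_v$ if $C=C_v$ with $v\in\Gamma$, and $X$ otherwise. Let $Y_C=Y\cap(X\times C)$, and let $\widetilde Y_C\subset\widetilde X_C\times C$ be its pullback minus the exceptional divisor. This is a very ample divisor. Choose a rational smooth point $b_v\in C_v$ of $B_0$ for each $v\in\Gamma$. We require that $Y$, its fiber over $t=1$, all $\widetilde Y_C$, and all $Y_{b_v}\subset X$ be smooth.

Each condition holds for general $Y$ by Step 2. Indeed, the relevant linear system separates tangent vectors off its base scheme, and the base scheme is smooth of dimension less than its codimension. There are $(2^\nu R)^{O(1)}$ conditions. Each asks for a smooth hyperplane section of a smooth variety of bounded dimension and of degree $(2^\nu R)^{O(1)}$. The dual varieties also have degree $(2^\nu R)^{O(1)}$, so we can find $Y$ over a field of the allowed size.

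The numbers $M^2$, $M\cdot K_B$, $K_B^2$, $c_2(B)$, $M\cdot B_1$ and the Betti numbers of $B$ and $B_1$ are at most $2^\nu R^{O(1)}$ in absolute value. By weak Lefschetz and the Chern class formula for the Euler characteristic, we can take $b\leq2^\nu R^{O(1)}$ for the map $t\colon Y\to\bP^1$. Here $e=n+1$.

\emph{Step 4: intersection numbers.} Put $N_\ell=H^{2e}_{Y_0}(Y,\bZ_\ell)$, the homology of $Y_0$ in degree $2e$, with the intersection pairing of $Y$. Let $z_v=[Z_v\times C_v]$, and let $x_C=x\cap[Y_C]$ for $x\in H^{2n}(X)$. We have
\[
x_C\cdot x'_{C'}=(C\cdot C')\int_X cL\,x\,x',\qquad x_C\cdot z_v=(C\cdot C_v)\int_{Z_v}x .
\]
Moreover $z_v\cdot z_w=0$ for $v\neq w$, and the normal bundle gives
\[
z_v^2=a(Z_v)\,C_v^2-\kappa(Z_v)\,M\cdot C_v .
\]
Put $u_v=z_v-((cL)^{-1}[Z_v])_{C_v}$. Then $cu_v$ is integral and fixed by $F$, and $u_v\cdot z_w=-G_{vw}$. Also $u_v$ is orthogonal to every $x_C$, and to every class $x\cap[Y_\beta]$ with $x\in H^{2n-2}(X)$ and $\beta\in B_0$. We call these two kinds of classes \emph{ambient}.

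The weight $0$ part of $N_\ell\otimes\bQ_\ell$ is the image of the homology of the smooth projective varieties $\widetilde Y_C$, since they cover $Y_0$. By weak Lefschetz on $\widetilde X_C\times C$, it is spanned by the ambient classes and the $z_v$.

Restrict $\gamma\in N_\ell$ to the smooth fiber $Y_{b_v}$. We obtain an integral class in $H^{2n}(Y_{b_v})$. By weights and the preceding paragraph, it lies in $H^{2n}(X,\bQ_\ell)\oplus\bQ_\ell[Z_v]$. Let $\rho_v(\gamma)$ be its coefficient of $[Z_v]$. As in the proof of Proposition \ref{square}, the sum is direct, and the pullback of this class to the blowup of $Y_{b_v}$ along $Z_v$ comes from $\widetilde X_{C_v}$. It does so integrally by weak Lefschetz, and so $\rho_v(\gamma)\in\bZ_\ell$. The functional $\rho_v$ is fixed by $F$, kills the ambient classes, and satisfies $\rho_v(z_w)=\delta_{vw}$. It follows that
\begin{equation}\label{pairing}
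\gamma\cdot u_v=-\sum_wG_{vw}\,\rho_w(\gamma)\qquad(\gamma\in N_\ell),
\end{equation}
as both sides agree on the generators of weight $0$ and vanish in other weights.

\emph{Step 5: conclusion.} Let $J$ be the cokernel of the map $N_\ell\to\operatorname{Hom}(N_\ell,\bZ_\ell)$ given by the pairing. By \eqref{pairing}, the functionals $\rho_w$ and evaluation at the $cu_v$ define maps
\[
\coker(cG_\ell)\to J\to\coker(cG_\ell),
\]
whose composite is multiplication by $c$. The image $\Psi$ of $\coker(cG_\ell)_{\tors}$ in $J$ is fixed by $F$. By duality, $J$ is the quotient of $J'=\coker(N_\ell\to H^{2e}(Y_0,\bZ_\ell))$ by a finite group. Let $\eta$ be the generic point of the strict henselization at $0$. Then $J'$ injects into the middle term of the exact sequence
\[
0\to H^1(I,H^{2e-1}(Y_{\overline\eta},\bZ_\ell(e)))\to H^{2e}(Y_\eta,\bZ_\ell)\to H^{2e}(Y_{\overline\eta},\bZ_\ell).
\]
By \cite{Gab}, a single integer $c'>0$ kills the torsion of $H^*(X,\bZ_\ell)$ for all $\ell$. By weak Lefschetz in $X\times B_{\overline\eta}$ and duality, it also kills the torsion of $H^*(Y_{\overline\eta},\bZ_\ell)$. Hence $c'^2\Psi$ is a subquotient of $H^1(I,\bT_\ell)_{\tors}$. Its order is at least $|\coker(cG_\ell)_{\tors}|\cdot|cc'^2|_\ell^{2^\nu}$. Now apply Proposition \ref{component}.
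\end{proof}

\begin{cor}\label{size}
In Proposition \ref{square}, we have $\log|c_t|\leq m^{O(1)}$.
\end{cor}

\begin{proof}
Take $\nu=0$ and a single vertex with label $Z$. With $d_v=c|\kappa(Z)|$ and $R=(-1)^n(t-ca(Z)+7c\kappa(Z))$, we get $G=|\kappa(Z)|(t-\lambda)$. If $\ell$ divides $c_t$, then it divides the nonzero element $t-\lambda_\ell$.
\end{proof}

\begin{cor}\label{sparse}
There are $\epsilon_0>0$ and $\theta=\theta_0+\theta_1\lambda$, with $\theta_0\in\bQ$ and $\theta_1\in\bQ^\times$, with the following property. Let $\nu\geq1$ and $D\geq2$. Let $S$ be a symmetric matrix indexed by vertices of $Q_\nu$ such that
\begin{itemize}
\item its off-diagonal entries lie in $D^{-1}\bZ\cap[0,\epsilon_0/\nu]$ and vanish outside the edges of $Q_\nu$;
\item each diagonal entry is $\theta$ or lies in $D^{-1}\bZ\cap[1-\epsilon_0,1+\epsilon_0]$, and the entry between two distinct vertices of the first kind is zero.
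\end{itemize}
Then $\log|\coker(S_\ell)_{\tors}|\leq2^\nu(\nu D)^{O(1)}$ for all $\ell$ larger than $\nu D$ and a fixed constant.
\end{cor}

\begin{proof}
Choose an integer $k\geq90$ with $\gamma=\sigma+k\kappa(Z')\neq0$, and put
\[
\theta=\bigl(a(Z)+(k-7)\kappa(Z)-\lambda/c\bigr)/\gamma .
\]
Let $D'$ be a fixed, sufficiently divisible multiple of $\nu D$, and let $R=kD'$. Give the vertices of the first kind the label $Z$ and $d_v=D'$. Give the others the label $Z'$ or $Z''$ according to their parity, and $d_v=D'(1+\gamma(S_{vv}-1)/\sigma)$. Put $m_{vw}=|\gamma|D'S_{vw}/\lambda_{cL}(Z_v,Z_w)$. These data are allowed if $\epsilon_0$ is small. Then $G=\gamma D'S$, after changing the signs of the basis vectors at the odd vertices if $\gamma<0$.
\end{proof}

\section{Fast matrix multiplication}
Say that a nonzero polynomial over $\bZ$ has \emph{size} at most $s$ if its degree is at most $s$ and its coefficients have absolute value at most $e^s$. The aim of this section is the following:

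\begin{prop}\label{small}
Let $\epsilon>0$. For every sufficiently large $\ell$, the reduction of $\lambda_\ell$ modulo $\ell$ is a root of a polynomial of size at most $(\log\ell)^{7\epsilon}$.
\end{prop}

We fix $\epsilon<1/10$, and implied constants may depend on it. Call a matrix \emph{elementary} if, after permuting rows and columns, it is a direct sum of a zero matrix of any shape and of blocks
\[
(1),\qquad(-1),\qquad\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\]
A \emph{circuit} of length $T$ for a matrix $U$ is a factorization $U=U_T\cdots U_1$ into elementary matrices. Its \emph{volume} is the sum of the dimensions of the $T+1$ spaces involved. Copying and addition have circuits. So any fixed integer matrix has one, and multiplication by any integer of absolute value less than $2^k$ has one of length and volume $O(k)$, where the length can be taken to depend only on $k$.

\begin{lem}\label{fast}
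There are integers $a\geq2$ and $b,\kappa_0\geq1$ with the following property. Put $h=a^k$ and $\mu=b^k$ for $k\geq1$. Let $\mathbf c$ be a row vector with at most $h$ entries, all integers in $[0,2^h)$. Then $\kappa_0^k\,\mathbf c\otimes I_\mu$ has a circuit of volume $O(\mu h^{1+\epsilon}\log h)$, whose length is $O(h)$ and is independent of $\mathbf c$.
\end{lem}

\begin{proof}
Lotti and Romani \cite{LR} proved that the exponent $\omega(1,1,r)$ for multiplying an $N\times N$ matrix by an $N\times N^r$ matrix satisfies $\omega(1,1,r)-r\to1$ as $r\to\infty$. So there are $a\geq2$ and $b$ such that the product of an $a\times a$ matrix $\xi$ and an $a\times b$ matrix $\eta$ has tensor rank $\rho\leq a^{1+\epsilon}b$ over $\bQ$. This means that
\[
\kappa_0\,\xi\eta=W_3\diag(W_1\xi)W_2\,\eta
\]
for fixed integer matrices $W_i$ and an integer $\kappa_0\geq1$, where the diagonal matrix has order $\rho\geq ab$. The $k$-th tensor power of this identity computes $\kappa_0^k\xi\eta$ for an $h\times h$ matrix $\xi$ and an $h\times\mu$ matrix $\eta$.

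Let the columns of $\xi$ be the binary digits of the entries of $\mathbf c$, completed by zeros. The entries of $W_1^{\otimes k}\xi$ are integers of absolute value $e^{O(k)}$. Each of $W_2^{\otimes k}$ and $W_3^{\otimes k}$ is a product of $k$ matrices $I\otimes W_i\otimes I$ between spaces of dimension at most $\rho^k$. Thus $\kappa_0^k\xi\otimes I_\mu$ has a circuit of length $O(k)$ and volume $O(k\rho^k)$.

It remains to apply $\mu$ copies of $(w_j)_{j<h}\mapsto\sum2^jw_j$. At stage $i$, replace pairs $(w,w')$ by $w+2^{2^i}w'$. This stage has length $O(2^i)$ and volume $O(h)$ for each copy, and there are $\lceil\log_2h\rceil$ stages.
\end{proof}

\begin{lem}\label{routing}
For $N\geq2$ there are an odd integer $\tau=O(\log N)$ and an integer $\nu$ with $2^\nu=O(N\log N)$, with the following property. Take a disjoint union of at most $N$ connected subgraphs of $Q_3$, a proper $2$-coloring of it, and a set of disjoint pairs of vertices of opposite colors. Join each pair by a new path of length $\tau$. Then the resulting graph is a subgraph of $Q_\nu$.
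\end{lem}

\begin{proof}
Embed the disjoint union in $Q_{\nu_0}$, with $2^{\nu_0}=O(N)$, so that colors are parities. Extend the pairs to a bijection from the even vertices to the odd vertices. Forgetting the first coordinate turns it into a permutation of $\{0,1\}^{\nu_0-1}$. By Bene\v s's theorem \cite{Ben}, this is a product of $2\nu_0-3$ permutations, each of which changes only one coordinate.

Let $J=2^{\nu_1}$ be minimal with $J\geq2\nu_0$, and add identity factors to get $J-1$ factors. Each factor lifts to a bijection between the parity classes which moves every vertex along an edge. Let $x=x_0,x_1,\dots,x_{J-1}$ be the successive images of an even vertex $x$, and let $0=\gamma_0,\gamma_1,\dots,\gamma_{J-1}$ be a Hamiltonian cycle of $Q_{\nu_1}$. The paths
\[
(x_0,0),\ (x_0,\gamma_1),\ (x_1,\gamma_1),\ (x_1,\gamma_2),\ \dots,\ (x_{J-1},\gamma_{J-1}),\ (x_{J-1},0)
\]
in $Q_{\nu_0+\nu_1}$ are disjoint, and have length $\tau=2J-1$.
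\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Choose $h=a^k$ with $h^{1+2\epsilon}\leq\log\ell<(ah)^{1+2\epsilon}$, and put $\mu=b^k$ and $d=\lfloor h/(\log h)^2\rfloor$. Write $\theta$ for $\theta_\ell$.

\emph{Step 1: a sparse matrix.} Let $n_1,\dots,n_d$ be integers in $[0,4^h)$. Write each $n_j$ as a sum of four squares, and let $\mathbf c$ be the row vector of the $4d$ nonnegative square roots. Put $\mathbf a=\kappa_0^k\mathbf c$. Consider the following two matrices with $4d\mu$ columns:
\[
U^{(1)}=\diag(1,\dots,d)\otimes I_4\otimes I_\mu,\qquad U^{(2)}=\mathbf a\otimes I_\mu .
\]
They have circuits of lengths $O(\log h)$ and $O(h)$, beginning with an identity matrix, and of volume $O(\mu h^{1+\epsilon}\log h)$. Take $\tau$ and $\nu$ from Lemma \ref{routing}, with $N$ a sufficiently large constant times $\mu h^{1+\epsilon}\log h$. Insert $\tau$ identity matrices between any two consecutive factors of each circuit.

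Let $z=\lceil3\nu/\epsilon_0\rceil=O(\log h)$. To a circuit $U=U_T\cdots U_1$ attach the quadratic form
\[
q(x_0,\dots,x_T)=\frac{|x_T|^2}z+\sum_{i=1}^T\eta_i^{\top}\Bigl(I-\frac{U_iU_i^{\top}}{z^2}\Bigr)^{-1}\eta_i,
\qquad\eta_i=x_i-\frac{U_ix_{i-1}}z .
\]
Put $V_i=z^{i-T}U_T\cdots U_{i+1}$. Then $x_T=V_0x_0+\sum_iV_i\eta_i$, and the sum $\sum_iV_i(I-U_iU_i^{\top}/z^2)V_i^{\top}$ telescopes to $I-V_0V_0^{\top}$. Hence the minimum of $q$ over $x_1,\dots,x_T$, that is, its Schur complement, is
\begin{equation}\label{schur}
(Ux_0)^{\top}(H-UU^{\top})^{-1}Ux_0,\qquad H=(z+1)z^{2T},
\end{equation}
and $H-UU^{\top}$ is positive definite. Let $q_1,q_2$ and $H_1,H_2$ correspond to our two circuits, with the variable $x_0$ in common. The integers $H_i$ do not depend on the $n_j$, and $\log H_1=O(\log^3h)$, $\log H_2=O(h\log^2h)$. In particular $H_1,H_2<\ell$.

Take a new variable $w$ with $4d\mu$ coordinates, and let $S$ be the matrix of
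\[
\theta|w|^2+\frac2z\,w\cdot x_0+|x_0|^2+q_1+q_2 .
\]
Apart from the entries $\theta$, it has denominators dividing $D=z(z^2-1)(z^2-2)$, and each entry differs from that of the identity matrix by at most $3/z$. Its graph consists of points, edges, $4$-cycles and stars with three edges, joined by paths of length $\tau$ with distinct endpoints.

Let $\widetilde S$ be the matrix of the signed double cover. Its vertices are $(v,\pm1)$, with diagonal entry $S_{vv}$. For $v\neq v'$, the entry between $(v,\delta)$ and $(v',\delta')$ is $|S_{vv'}|$ if $\delta\delta'S_{vv'}>0$, and zero otherwise. Over $\bZ_\ell$, the matrix $S$ is a direct summand of $\widetilde S$. The $4$-cycles lift to $8$-cycles, which lie in $Q_3$. So Lemma \ref{routing} and Corollary \ref{sparse} apply to $\widetilde S$, and give
\begin{equation}\label{bound}
\log|\coker(S)_{\tors}|\leq\mu h^{1+\epsilon}(\log h)^{O(1)}<\mu\log\ell .
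\end{equation}

\emph{Step 2: its determinant.} Put $\omega=H_1(z^2\theta-1)$. This is a nonconstant affine function of $\lambda_\ell$, whose coefficients are rational numbers of logarithmic height $O(\log^3h)$. If $\theta$ or some $\omega+j^2$, $1\leq j\leq d$, is divisible by $\ell$, we are done. So assume that they are units. By \eqref{schur}, eliminating all variables except $x_0$ leaves $\mu$ copies of
\[
\diag\Bigl(\frac{\omega+j^2}{z^2\theta(H_1-j^2)}\Bigr)_{j\leq d}\otimes I_4+\frac{\mathbf a^{\top}\mathbf a}{H_2-|\mathbf a|^2}.
\]
Up to a unit, this matrix has determinant
\[
\Delta=H_2-(1+z^2\theta)\kappa_0^{2k}\sum_jn_j+H_1z^4\theta^2\kappa_0^{2k}\sum_j\frac{n_j}{\omega+j^2}.
\]
The eliminated block has nonzero determinant in $\bZ_\ell$. Thus $\det S$ is $\Delta^\mu$ times a nonzero element of $\bZ_\ell$. By \eqref{bound}, $\Delta$ is either zero or a unit.

Let $P\in\bZ[T]$ have degree $\leq d-2$ and coefficients of absolute value at most $e^{2d}$. The partial fraction expansion
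\[
\frac{(2d)!\,P(T)}{\prod_j(T+j^2)}=\sum_j\frac{n_j(P)}{T+j^2},\qquad
n_j(P)=\pm2j^2\binom{2d}{d+j}P(-j^2),
\]
has $\sum_jn_j(P)=0$ and $|n_j(P)|\leq4^{h-1}$. Take $n_j=4^{h-1}+n_j(P)$. Then $\Delta=\alpha+\beta P(\omega)$, where $\alpha\in\bZ_\ell$ and $\beta\in\bZ_\ell^\times$ do not depend on $P$.

Let $\Lambda\subset\bZ^{d-1}$ be the lattice of polynomials of degree $\leq d-2$ vanishing at $\omega$ modulo $\ell$. It cannot contain $d-1$ independent vectors of length $\leq e^d$. Otherwise, some $P$ of length $\leq de^d$ would make $\Delta$ divisible by $\ell$. Since these vectors span over $\bQ$, one of them has a nonzero value at $\omega$, and adding it to $P$ if necessary would make $\Delta$ nonzero.

\emph{Step 3: a small equation.} We argue with linear recurrences, as in \cite{DS}. By the transference theorem \cite{Ban}, there is a nonzero vector $y=(y_0,\dots,y_{d-2})\in\ell\Lambda^\vee\subset\bZ^{d-1}$ of length at most $d\ell e^{-d}$. It is orthogonal to every element of $\Lambda$ of length less than $e^d/d$.

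Put $r=\lceil3\log\ell/d\rceil\leq h^{3\epsilon}$. By the pigeonhole principle, $\Lambda$ contains a nonzero polynomial of degree $\leq r$ with coefficients of absolute value at most $e^{d/2}$. Some primitive irreducible factor $P_0$ lies in $\Lambda$, and its length is less than $e^d/d$. Let $r_0$ be its degree. Then $y$ is orthogonal to all $T^iP_0$ of degree $\leq d-2$, so it satisfies the recurrence defined by $P_0$.

Put $d'=d-1-r_0$. Since $P_0$ is irreducible, the $r_0$ vectors $(y_i,\dots,y_{i+d'-1})$, $0\leq i<r_0$, are linearly independent. They lie in the orthogonal complement of the saturated sublattice of $\bZ^{d'}$ spanned by the $T^iP_0$, $i<d'-r_0$. A saturated sublattice and its orthogonal complement have the same covolume, which is therefore at most $\ell^{r_0}$. On the other hand, the product of $P_0$ with a monic real polynomial has length at least the Mahler measure $M(P_0)$. By Gram--Schmidt, the covolume is at least $M(P_0)^{d'-r_0}$.

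Hence $\log M(P_0)\leq r^2$, and $P_0$ has size $O(h^{6\epsilon})$. Substituting the expression of $\omega$ in terms of $\lambda_\ell$ and clearing denominators gives the required polynomial.
\end{proof}

\section{Rationality of the inverse Lefschetz operator}\label{sec:rational}

\begin{proof}[Proof of Theorem \ref{main:general}]
We show that Proposition \ref{square}, Corollary \ref{size} and Proposition \ref{small} force $\lambda$ to be rational.

Let $y$ be a large integer, and put $s=y^{1/3}$. Let $m$ be a power of $2$ in $[y^3,2y^3]$. Put $x=\exp(y^k)$, where the constant $k$ is fixed below. By Proposition \ref{small}, for each $\ell\in[x/2,x]$, the reduction of $\lambda_\ell$ is a root of a primitive irreducible polynomial of size at most $s$. There are at most $e^{2s^2}$ such polynomials. So one of them, say $P$, works for a set $\cP$ of at least $xe^{-3s^2}$ primes.

Let $\alpha$ be a root of $P$, and put $E=\bQ(\alpha)$. Let $\Xi\subset E^\times/E^{\times2}$ be the subgroup generated by the elements
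\[
\xi_t=c_t(t-\alpha),\qquad t\in\Theta_m\setminus\{\alpha\}.
\]
They are units away from the primes dividing the leading coefficient of $P$ and the integers $c_tP(t)$. By Corollary \ref{size}, there is a constant $k_1\geq1$, independent of $k$, such that the following are at most $\exp(y^{k_1})$ in absolute value: these integers, the discriminants of $P$ and $E$, and the norms of the conductors of the primitive quadratic characters $\chi_\xi$, $\xi\in\Xi$. We take $k=k_1+2$.

\emph{An upper bound for $\Xi$.} For $\ell\in\cP$ there is a prime $\mathfrak l$ of $E$ of norm $\ell$ with $\alpha\equiv\lambda_\ell$. Each $\xi_t$ is a unit at $\mathfrak l$, congruent to the square $c_t(t-\lambda_\ell)$. So $\chi_\xi(\mathfrak l)=1$ for all $\xi\in\Xi$. Consider the sums
\[
S(\xi)=\sum_{\mathfrak a}\chi_\xi(\mathfrak a)e^{-N\mathfrak a/x}
\]
over the nonzero ideals of $\cO_E$. For $\xi\neq1$, write $S(\xi)$ as the Mellin integral of $L(w,\chi_\xi)\Gamma(w)x^w$ and move the contour to $\operatorname{Re}w=1/2$. The convexity bound gives $|S(\xi)|\leq x^{1/2}\exp(O(y^{k_1}))\leq x^{2/3}$. For $\xi=1$, taking $w=1+1/\log x$ gives
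\[
S(1)\leq x^w\zeta_E(w)\leq ex(1+\log x)^s .
\]
Since $\sum_\xi\chi_\xi(\mathfrak a)\geq0$ for all $\mathfrak a$, we obtain
\[
e^{-1}|\Xi|\,xe^{-3s^2}\leq ex(1+\log x)^s+|\Xi|\,x^{2/3}.
\]
Thus $\dim_{\bF_2}\Xi=O(s^2)=O(y^{2/3})$.

\emph{A lower bound for $\Xi$.} Now consider primes $\ell\in[y,2y]$. Discard the $O(s^2)$ primes dividing the leading coefficient or the discriminant of $P$. Call a remaining prime \emph{bad} if there is a prime $w_\ell\mid\ell$ of $E$ with $\alpha\not\equiv\lambda_\ell\pmod{w_\ell}$. Fix such a $w_\ell$, which is unramified.

For each bad $\ell$, we can choose $t\in\Theta_m$ such that $t-\lambda_\ell$ has valuation $1$, and $t$ is congruent to neither $\lambda_{\ell'}$ nor $\alpha$ modulo $w_{\ell'}$ for any other bad $\ell'$. Indeed, $\Theta_m$ is an arithmetic progression of length at least $y^3/3$ whose difference is a power of $2$. Among its elements congruent to $\lambda_\ell$ modulo $\ell$, the excluded proportion is at most $\sum_{\ell'}2/\ell'+O(1/y)=o(1)$. For this $t$, the integer $c_t$ is divisible by $\ell$ and by no other bad prime. So $\xi_t$ has valuation $1$ at $w_\ell$ and valuation $0$ at the other $w_{\ell'}$. These elements are independent in $\Xi$, and hence there are $O(y^{2/3})$ bad primes.

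\emph{Conclusion.} If $\deg P\geq2$, every remaining prime would be bad. So $\alpha=\alpha_y$ is a rational number of height at most $e^s$, and $\lambda_\ell\equiv\alpha_y\pmod\ell$ for all but $O(y^{2/3})$ primes in $[y,2y]$. The numerator of $\alpha_y-\alpha_{y+1}$ is at most $e^{3s}$, and is divisible by $\gg y/\log y$ primes, so it is zero. Thus $\alpha$ is independent of $y$ for large $y$, and $\lambda_\ell\equiv\alpha\pmod\ell$ for a set of primes of density one.

Now let $m$ be any large integer and $t\in\Theta_m$. The rational number $c_t(t-\alpha)$ is a square modulo a set of primes of density one, so it is a square. Therefore $(t-\alpha)(t-\lambda_\ell)$ is a square in $\bQ_\ell$ for \emph{every} $\ell$. The union of the $\Theta_m$ is dense in $\bZ_\ell$, so this holds for all $t\in\bZ_\ell$. If $\lambda_\ell\neq\alpha$, then $t=\lambda_\ell+\ell^j$ gives an element of odd valuation for a suitable large $j$. Hence $\lambda_\ell=\alpha$.
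\end{proof}

\section{Tate classes on abelian varieties}\label{sec:tate}
To conclude, we apply Theorem \ref{main:general} to varieties fibered over curves.

\begin{lem}\label{pencil}
Let $X$ be a smooth projective variety of dimension $2n+1$ over $\bF$ with an ample class $L$. Let $f\colon X\to C$ be a morphism onto a smooth projective curve, with a smooth fiber $X_s$ of class $\varphi$. Let $\xi,\xi'\in H^{2n}(X,\bQ_\ell)$, with $\xi|_{X_s}$ primitive. Suppose that $\varphi\xi$ and $\varphi\xi'$ are the classes of algebraic cycles $y,y'$ with $\bQ$-coefficients. Then $\int_{X_s}\xi\xi'$ is a rational number which depends only on $(X,L,f,y,y')$, and not on $\ell$.
\end{lem}

\begin{proof}
Let $P^i$ be the perverse cohomology sheaves of $Rf_*\bQ_\ell[2n+1]$. By the decomposition theorem \cite{BBD}, the perverse filtrations on $H^{2n}(X)$ and $H^{2n+2}(X)$ have the following graded pieces, from bottom to top:
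\[
H^1(P^{-2}),\ H^0(P^{-1}),\ H^{-1}(P^0)\qquad\text{and}\qquad H^1(P^0),\ H^0(P^1),\ H^{-1}(P^2).
\]
The top pieces are the monodromy invariants in the cohomology of $X_s$. By the hard Lefschetz theorems of \cite{BBD}, $L$ induces $H^0(P^{-1})\cong H^0(P^1)$, and $H^1(P^0)=\varphi H^{2n}(X)$.

Let $U\subset H^{2n}(X_s)$ be the space of primitive invariant classes, and let $u\in U$. By the above, $u$ has a lift $\widetilde u$ with $L\widetilde u=\varphi\xi_1$ for some $\xi_1$. Write $\xi_1|_{X_s}=u_1+L\eta|_{X_s}$ with $u_1\in U$ and $\eta\in H^{2n-2}(X)$. Replacing $\widetilde u$ by $\widetilde u-\varphi\eta$, we may assume $\xi_1|_{X_s}\in U$. Note that $\varphi\xi_1$ depends only on $\xi_1|_{X_s}$. Doing this for a basis of $U$, we obtain a linear section $\sigma\colon U\to H^{2n}(X)$ and an endomorphism $T$ of $U$ such that $(L+t\varphi)\sigma(u)=\varphi\,\sigma((T+t)u)$. Hence, for large integers $t$,
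\[
\lambda_{L+t\varphi}(y,y')=\int_{X_s}(T+t)^{-1}(\xi|_{X_s})\cdot\xi' .
\]
The right side is a rational function of $t$. By Theorem \ref{main:general}, it lies in $\bQ(t)$ and is independent of $\ell$. Its coefficient of $1/t$ at infinity is $\int_{X_s}\xi\xi'$.
\end{proof}

Let $A$ be as in Theorem \ref{main:abelian}. Spread it out to an abelian scheme over a smooth, geometrically connected, affine variety over a finite field, and let $\cA\to S$ be the base change to $\bF$. Let $U^n_\ell$ be the space of global sections of the local system $s\mapsto H^{2n}(\cA_s,\bQ_\ell)$. This local system is pure and semisimple \cite{Del}. So $\dim U^n_\ell$ can be read off from the top weight factor of its $L$-function, and is independent of $\ell$.

Replace $K$ by a finite extension, and $S$ by a connected finite \'etale cover, so that these dimensions are maximal. Then further covers do not enlarge $U_\ell^n$, and $\cT^n_\ell(A)$ is the subspace of $U^n_\ell$ fixed by a power of Frobenius. For $s\in S(\bF)$, let
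\[
\pi_s\colon H^{2n}(\cA_s,\bQ_\ell)\to U^n_\ell
\]
be the unique monodromy-equivariant projection. It commutes with a power of Frobenius, so $\pi_s(\cT^n_\ell(\cA_s))=\cT^n_\ell(A)$.

\begin{prop}\label{transport}
Let $s,s'\in S(\bF)$ and $z\in\cZ^n_{\num}(\cA_s)_{\bQ}$. There is an element of $\cZ^n_{\num}(\cA_{s'})_{\bQ}$ whose $\ell$-adic class is $(\pi_sz)_{s'}$ for every $\ell$.
\end{prop}

\begin{proof}
By Theorem \ref{finite}, such an element is determined by one $\ell$, so it suffices to treat two primes $\ell,\ell'$ at a time. By Bertini's theorem and the usual Frattini argument, there is a smooth connected curve $C^\circ\to S$ passing through $s$ and $s'$, with the same monodromy groups as $S$ for $\ell$ and $\ell'$. Finite covers of $C^\circ$ do not change $\pi_s$ and $\pi_{s'}$. After such a cover, the abelian scheme has semistable reduction, and by \cite{Kun} it is an open subvariety of a smooth projective variety fibered over the compactification $C$ of $C^\circ$. Let $L$ be a very ample class on this variety.

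The map $\pi_s$ commutes with $L$, and the Lefschetz decomposition on $\cA_s$ preserves algebraic classes. So we may assume that $z$ is primitive and $1\leq n\leq g/2$. Since $(\pi_sz)_{s'}$ is a Tate class, it suffices by Theorem \ref{finite} to show that
\begin{equation}\label{number}
\int_{\cA_{s'}}L^{g-2n}\cdot\pi_sz\cdot z'=\int_{\cA_{s'}}L^{g-2n}\cdot\pi_sz\cdot\pi_{s'}z'
\end{equation}
is rational, and the same for $\ell$ and $\ell'$, for every $z'\in\cZ^n_{\num}(\cA_{s'})_{\bQ}$.

Let $X$ be a general intersection of $g-2n$ members of $|L|$, so that $X$, $X_s$ and $X_{s'}$ are smooth. By the invariant cycle theorem, the restrictions of $\pi_sz$ and $\pi_{s'}z'$ to the fibers of $X$ lift to classes $\xi,\xi'\in H^{2n}(X)$. The class $\xi|_{X_s}$ is primitive. For $\eta\in H^{2n}(X)$, the functional $u\mapsto\int_{X_s}u\,\eta$ on $H^{2n}(\cA_s)$ is monodromy-invariant, so it has the same value on $z$ and on $\pi_sz$. By Poincar\'e duality, $\varphi\xi$ is the pushforward of the algebraic cycle $z|_{X_s}$. Likewise $\varphi\xi'$ is the pushforward of $z'|_{X_{s'}}$. The number \eqref{number} equals $\int_{X_s}\xi\xi'$, and Lemma \ref{pencil} applies.
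\end{proof}

\begin{proof}[Proof of Theorem \ref{main:abelian}]
Fix $s\in S(\bF)$. Let $\cR^n(A)$ be the set of families $u\in\prod_\ell\cT^n_\ell(A)$ such that $u_s$ is the class of a single element of $\cZ^n_{\num}(\cA_s)_{\bQ}$. These sets form a graded $\bQ$-algebra. Since $\pi_s(u_s)=u$, Proposition \ref{transport} shows that the definition is independent of $s$. It is therefore unchanged by shrinking $S$ or passing to a cover, and depends only on $A$. Algebraic cycles specialize to algebraic cycles, which gives (1).

By Proposition \ref{transport} with $s'=s$, the projections $\pi_s$ for all $\ell$ come from one idempotent endomorphism of $\cZ^n_{\num}(\cA_s)_{\bQ}$. Its image is $\cR^n(A)$. By Theorem \ref{finite},
\[
\cR^n(A)\otimes\bQ_\ell=\pi_s(\cT^n_\ell(\cA_s))=\cT^n_\ell(A),
\]
which is (2). Finally, specialization embeds $\cR^*(A)$ in $\cZ^*_{\num}(\cA_s)_{\bQ}$, compatibly with products and degrees, and a polarization specializes to a polarization. So (3) follows from the Hodge standard conjecture for $\cA_s$.
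\end{proof}

\end{document}
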